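\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ical}{\mathcal I}
\newcommand{\ncal}{\mathcal N}
\newcommand{\ocal}{\mathcal O}
\newcommand{\ucal}{\mathcal U}
\newcommand{\xcal}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\kahler}{K\"ahler }
\newcommand{\szego}{Szeg\H{o} }

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Random projective hypersurfaces]
{Random projective hypersurfaces: an obstruction to negative holomorphic sectional curvature}
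\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A general hypersurface of large degree in $\CP^m$ is Kobayashi hyperbolic. We show that, when $m$ is large, it is not true that a general such hypersurface carries a \kahler metric of negative holomorphic sectional curvature. For every $m\ge m_0$ and every degree $N\ge2$, there is a nonempty open set of smooth hypersurfaces on which every \kahler metric has positive holomorphic sectional curvature in some direction. A Gaussian random hypersurface of degree $N\le e^{cm}$ belongs to this set with probability at least $1-e^{-cm^2}$. The obstruction is an integral inequality for the curvature, obtained by conditioning a Gaussian random polar section to vanish at a point.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the curvature of arbitrary \kahler metrics on a smooth hypersurface $Z$ of degree $N$ in $\CP^m$. If $g$ is a \kahler metric on $Z$ with curvature tensor $R$, we write
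\begin{equation}\label{H}
H_g(u):=R(u,\bar u,u,\bar u),\qquad u\in T^{1,0}Z,
\end{equation}
so that $H_g(u)/|u|_g^4$ is the holomorphic sectional curvature. The problem we address is the curvature version of Kobayashi's hyperbolicity conjecture:
\begin{quote}
{\it Does a general hypersurface of large degree in $\CP^m$ carry a \kahler metric of negative holomorphic sectional curvature?}
\end{quote}
For $m=2$ the answer is yes, by uniformization. Our main result, Theorem \ref{random}, shows that the answer is no for all sufficiently large $m$, however large the degree. Even nonpositive holomorphic sectional curvature is excluded on an open set of hypersurfaces.

A projective manifold with a \kahler metric of negative holomorphic sectional curvature is hyperbolic \cite{GR,Ko} and has ample canonical bundle \cite{WY}; see the survey \cite{Di}. A general hypersurface of large degree has both properties. The second follows from adjunction. The first was conjectured in \cite{Ko} and proved by Siu \cite{Si} and Brotbek \cite{Br}, and B\'erczi and Kirwan \cite{BK} obtained a degree bound that is polynomial in $m$. (The recent preprint \cite{KH}, which we do not use, treats almost every hypersurface in degrees linear in $m$.) The proofs in \cite{Si,Br,BK} rest on jet differentials and do not produce a \kahler metric.

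Three earlier results come close to the question. Mohsen \cite{Mo} constructed $n$-dimensional complete intersections of large degree in $\CP^m$, for $m\ge3n$, whose induced metric has negative holomorphic sectional curvature. In the other direction, Demailly \cite[\S8]{De} constructed hyperbolic projective surfaces with no Hermitian metric of negative holomorphic sectional curvature. His obstruction is a curve whose genus is too small for its singularities, and we know of no such curve on a general hypersurface of large degree. Finally, the vanishing theorems of Sakai \cite{Sa} and Schneider \cite{Sc} show that a hypersurface of dimension at least two never has ample cotangent bundle, so it cannot have negative {\it bisectional} curvature. To our knowledge the question above has remained open for every $m\ge3$. Curvature statistics of random hypersurfaces have been studied for the induced metric by Ancona and Gayet \cite{AG1,AG2}.

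We now fix the notation for the statements. Let $s\in H^0(\CP^m,\ocal(N))$ have a smooth zero divisor $Z=Z_s$, and put $n=m-1$. Let $Q_z$ be the second fundamental form of $Z$ at $z$ for the Fubini--Study metric. It is a complex symmetric bilinear form, so there is a Fubini--Study orthonormal basis $e_1,\dots,e_n$ of $T^{1,0}_zZ$ with
\begin{equation}\label{takagi}
Q_z(e_i,e_j)=\si_i\de_{ij},\qquad \si_1\ge\dots\ge\si_n\ge0 .
\end{equation}
We write $|\si|^2=\sum\si_i^2$. A vector $u$ with $Q_z(u,u)=0$ is called {\it asymptotic}. Given any \kahler metric $g$ on $Z$, we take the components of its curvature in this basis and set
\begin{equation}\label{I}
\ical_g(z):=|\si|^2\sum_{i,j}R_{i\bar ij\bar j}-\sum_{i,j}\si_i\si_jR_{i\bar ji\bar j}.
\end{equation}
The basis and the numbers $\si_i$ depend only on the embedding, and the $e_i$ need not be orthonormal for $g$.

The starting point is an inequality valid on every smooth hypersurface of dimension and degree at least two.

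\begin{maintheo}\label{integral}
Let $Z\subset\CP^{n+1}$ be a smooth hypersurface of degree $N\ge2$, where $n\ge2$. Then every \kahler metric $g$ on $Z$ satisfies
$$\int_Z\ical_g\,d\vol>0,$$
where $d\vol$ is the Fubini--Study volume measure of $Z$.
\end{maintheo}

When no single principal curvature dominates, the sign of $\ical_g$ is controlled by $H_g$ on asymptotic vectors. This gives the obstruction.

\begin{maintheo}\label{obstruction}
There is an absolute constant $\theta\in(0,\frac12]$ with the following property. Let $Z$ be as in Theorem \ref{integral}, and suppose that
\begin{equation}\label{balanced}
\si_1^2\le\theta\,|\si|^2\qquad\mbox{at every point of }Z.
\end{equation}
Then for every \kahler metric $g$ on $Z$ there is an asymptotic vector $u$ with $H_g(u)>0$.
\end{maintheo}

We find hypersurfaces satisfying \eqref{balanced} in the unitarily invariant Gaussian ensemble
\begin{equation}\label{ensemble}
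s(z)=\sum_{|\alpha|=N}\xi_\alpha\sqrt{\frac{N!}{\alpha!}}\;z^\alpha,
\end{equation}
where the $\xi_\alpha$ are independent standard complex Gaussian variables.

\begin{maintheo}\label{random}
There are absolute constants $m_0$ and $c>0$ such that the following holds for all $m\ge m_0$ and all $N\ge2$. There is a nonempty open set $\ucal_N\subset H^0(\CP^m,\ocal(N))$ such that, for every $s\in\ucal_N$, the hypersurface $Z_s$ is smooth and admits no \kahler metric of nonpositive holomorphic sectional curvature. If $N\le e^{cm}$, then
$$\Prob(s\in\ucal_N)\ge1-e^{-cm^2}.$$
\end{maintheo}

Open sets are taken in the Euclidean topology. Since $\ucal_N$ has positive measure, the question has a negative answer whether `general' means outside a proper algebraic subset, outside countably many of them, or outside a null set.

By \cite{BK}, there is a polynomial $N_1(m)$ such that, for each $N\ge N_1(m)$, the hypersurfaces of degree $N$ in a nonempty Zariski open set are hyperbolic. That set is dense and has full measure, so Theorem \ref{random} has the following consequence.

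\begin{maincor}\label{hyperbolic}
Let $m\ge m_0$ and $N\ge N_1(m)$. There is a nonempty open set of smooth hypersurfaces of degree $N$ in $\CP^m$ which are Kobayashi hyperbolic and admit no \kahler metric of nonpositive holomorphic sectional curvature. If also $N\le e^{cm}$, a Gaussian random hypersurface has both properties with probability at least $1-e^{-cm^2}$.
\end{maincor}

The constant $m_0$ given by the proof is effective but very large. We do not decide the question for small $m\ge3$, nor its analogue for Hermitian metrics; see \S\ref{limits}.

\subsection{The role of conditioning}

A point $q$ determines the polar divisor $\Gamma_q\subset Z$, consisting of the points whose projective tangent hyperplane contains $q$. Along $\Gamma_q$, the lines through $q$ are tangent to $Z$. This classical picture lies behind the failure of ampleness mentioned above. By the Bochner formula, it forces some bisectional curvatures along $\Gamma_q$ to be positive. A single polar does not give the same conclusion for holomorphic sectional curvature, so we let $q$ be Gaussian and average.

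To compute the average we use a Kac--Rice formula, whose conditioning resembles that of Shiffman, Zelditch and Zhong \cite{SZZ}. They observe that a Gaussian section conditioned to vanish at a point is again Gaussian, with covariance obtained by removing one coherent state, and they describe the conditioning by Leray forms. Here the random section is the equation of $\Gamma_q$. Conditioning it to vanish at $z$ turns $q$ into a Gaussian tangent vector at $z$, and a fourth moment of that vector is $\ical_g(z)$.

For Theorem \ref{obstruction}, we bound $\ical_g$ by an average of $H_g$ over random asymptotic vectors. Averaging $H_g$ over random vectors is a device of Berger \cite{Be} and Royden \cite{Ro}. The new difficulty is that the vectors must lie on the quadric $Q_z(u,u)=0$. For Theorem \ref{random}, we use a net argument as in \cite{SZ} and, in high degree, the Lov\'asz local lemma. The idea of assembling a section with prescribed local properties from localized pieces is due to Donaldson \cite{Do}, and it was applied to curvature in \cite{Mo}.

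\section{Background}

This section collects the geometric conventions and the probabilistic facts used below. The letters $C,C_0,C_1$ denote absolute constants.

\subsection{Complex geometry}

Let $V=\C^{m+1}$ with its standard Hermitian product. We represent a point of $\CP^m$ by a unit vector $z\in V$ and identify its holomorphic tangent space with $z^\perp$. The norm of $z^\perp$ gives the Fubini--Study metric, with distance $\dist(z,w)=\arccos|\langle z,w\rangle|$. If $\mu$ is the invariant probability measure, a ball of radius $r\le\pi/2$ has measure $\sin^{2m}r$. Norms without a subscript refer to this metric. For a bilinear form $A$, we write $|A|$ for the Hilbert--Schmidt norm and $\|A\|$ for the operator norm.

A section $s$ of $\ocal(N)$ is a homogeneous polynomial on $V$, with derivatives $D^ks_z$. Euler's identities read
\begin{equation}\label{euler}
Ds_z(z)=Ns(z),\qquad D^2s_z(z,w)=(N-1)Ds_z(w).
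\end{equation}
If $Z=Z_s$ is smooth and $z\in Z$, the holomorphic tangent space and the second fundamental form are
\begin{equation}\label{Q}
T_z=z^\perp\cap\ker Ds_z,\qquad Q_z=\frac{D^2s_z|_{T_z}}{|Ds_z|}.
\end{equation}
Changing the unit representative multiplies $Q_z$ by a phase, which affects none of our quantities. In any orthonormal basis of $T_z$, formula \eqref{I} becomes
$$\ical_g=|Q|^2\sum R_{i\bar ij\bar j}-\sum\overline{Q_{ik}}\,Q_{jl}\,R_{i\bar jk\bar l},$$
so $\ical_g$ is a well-defined smooth function on $Z$.

Our sign convention for the curvature of a \kahler metric is
$$R_{i\bar jk\bar l}=-\partial_k\bar\partial_lg_{i\bar j}+\sum_{a,b}g^{a\bar b}\,\partial_kg_{i\bar b}\,\bar\partial_lg_{a\bar j}.$$
This tensor has the symmetries
\begin{equation}\label{symm}
R_{i\bar jk\bar l}=R_{k\bar ji\bar l}=R_{i\bar lk\bar j}=\overline{R_{j\bar il\bar k}}.
\end{equation}
If $X$ is a holomorphic section of a Hermitian holomorphic vector bundle with Chern curvature $\Theta$, the Bochner formula states that
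\begin{equation}\label{bochner}
(\partial\bar\partial|X|^2)(w,\bar w)=|\nabla_wX|^2-\langle\Theta(w,\bar w)X,X\rangle .
\end{equation}
The tautological bundle $\ocal(-1)$ has $\Theta(w,\bar w)=-|w|^2$.

\subsubsection{The \szego kernel}

Let $d_N=\binom{N+m}m$, and give $H^0(\CP^m,\ocal(N))$ the norm whose square is $d_N\int|s|^2\,d\mu$. The monomials in \eqref{ensemble} then form an orthonormal basis, and the \szego kernel is $\langle z,w\rangle^N$. The coherent states $\Phi_w(z)=\langle z,w\rangle^N$ satisfy $\langle s,\Phi_w\rangle=s(w)$. Hence
\begin{equation}\label{resolution}
d_N\int_{\CP^m}\Phi_w\otimes\Phi_w^*\,d\mu(w)=\operatorname{Id}.
\end{equation}

\subsection{Probability}

A standard Gaussian vector $v\in\C^n$ has density $\pi^{-n}e^{-|v|^2}$ and fourth moments
\begin{equation}\label{wick}
\E(v_i\bar v_jv_k\bar v_l)=\de_{ij}\de_{kl}+\de_{il}\de_{kj}.
\end{equation}

Let $Y$ be a real polynomial of degree at most $3$ in independent uniform signs. Bonami's inequality \cite[\S9.1]{OD} says that $\E Y^4\le9^3(\E Y^2)^2$. H\"older's inequality $\|Y\|_2^3\le\|Y\|_1\|Y\|_4^2$ then gives
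\begin{equation}\label{bonami}
\E|Y|\ge\tfrac1{27}\|Y\|_2 .
\end{equation}

We use the Lov\'asz local lemma in its symmetric form \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$ and is independent of the family of all the others, apart from at most $\Delta$ of them. If $ep(\Delta+1)\le1$, then with positive probability none of the events occurs.

The last fact is a form of the central limit theorem, proved by Lindeberg's method.

\begin{lem}\label{clt}
Let $\zeta_i$ be independent and uniform on the unit circle, and let $t_i\ge0$. Then
$$\left|\,\E\Big|\sum t_i\zeta_i\Big|-\frac{\sqrt\pi}2\Big(\sum t_i^2\Big)^{1/2}\right|\le C\Big(\sum t_i^3\Big)^{1/3}.$$
\end{lem}

\begin{proof}
The function $f(x)=(|x|^2+h^2)^{1/2}$ on $\C$ is within $h$ of $|x|$, and its third derivatives are bounded by $Ch^{-2}$. Replace the $\zeta_i$ one at a time by independent standard complex Gaussians, which have the same moments of order one and two. By Taylor's formula, $\E f(\sum t_i\zeta_i)$ changes by at most $Ch^{-2}\sum t_i^3$ in total. A standard complex Gaussian has mean modulus $\sqrt\pi/2$. Now take $h=(\sum t_i^3)^{1/3}$.
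\end{proof}

\section{Conditioning a random polar section}\label{conditioning}

In this section and the next, $Z=Z_s$ is a fixed hypersurface as in Theorem \ref{integral}. For $q\in V$, the {\it polar section} and the {\it polar divisor} are
$$P_q(z)=Ds_z(q),\qquad \Gamma_q=\{z\in Z:P_q(z)=0\}.$$
Thus $P_q\in H^0(Z,\ocal(N-1))$. We let $q$ be a standard Gaussian vector in $V$, so that $P_q$ is a Gaussian random section.

As in \cite[\S3]{SZZ}, we define $\E[\;\cdot\mid P_q(z)=0]$ to be integration against the standard Gaussian measure of the hyperplane $V_z=\ker Ds_z$. Its covariance is $\operatorname{Id}-\nu\otimes\nu^*$, where $\nu$ is a unit normal to $V_z$; the section $P_\nu$ is the coherent state of the polar system at $z$. By \eqref{euler}, there is an orthogonal splitting $V_z=\C z\oplus T_z$. For $q\in V_z$ we write
\begin{equation}\label{v}
q=q_0z+v,\qquad v=v(z,q)\in T_z .
\end{equation}
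Under the conditional measure, $v$ is a standard Gaussian vector in $T_z$.

\subsection{The Leray formula}

By \eqref{euler} and \eqref{Q}, the derivative of $P_q$ at a point $z\in\Gamma_q$ in a direction $w\in T_z$ is
\begin{equation}\label{dP}
D^2s_z(q,w)=|Ds_z|\,Q_z(v,w).
\end{equation}
The incidence set $\xcal=\{(z,q)\in Z\times V:P_q(z)=0\}$ is a holomorphic vector bundle over $Z$ with fibers $V_z$. Sard's theorem for the projection $\xcal\to V$ shows that $P_q$ vanishes transversally for almost every $q$. For such $q$, the divisor $\Gamma_q$ is a compact complex manifold of dimension $n-1\ge1$, with holomorphic tangent space $\ker Q_z(v,\cdot)$ at $z$. It is nonempty because $N\ge2$.

The next lemma is a Kac--Rice formula of the type used in \cite{BSZ}.

\begin{lem}\label{leray}
Let $\psi$ be a measurable function on $\xcal$ with at most polynomial growth in $q$. Then
$$\E\int_{\Gamma_q}\psi(z,q)\,d\vol(z)=\frac1\pi\int_Z\E\Big[\,|Q_z(v,\cdot)|^2\,\psi(z,q)\,\Big|\,P_q(z)=0\Big]\,d\vol(z).$$
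\end{lem}

\begin{proof}
Give $\xcal$ the metric induced from $Z\times V$. At $(z,q)\in\xcal$, the partial differentials of the defining function $P_q(z)$ in $q$ and in $z$ have norms $|Ds_z|$ and $|Ds_z|\,\kappa$, where $\kappa=|Q_z(v,\cdot)|$. The real Jacobians of the projections of $\xcal$ to $Z$ and to $V$ are therefore $1/(1+\kappa^2)$ and $\kappa^2/(1+\kappa^2)$. Consider
$$\int_\xcal\psi\;\frac{\kappa^2}{1+\kappa^2}\;\pi^{-m-1}e^{-|q|^2}\,d\vol .$$
The coarea formula for the projection to $V$ gives the left side of the lemma. The coarea formula for the projection to $Z$ gives the right side, since the standard Gaussian density on $V_z$ is $\pi^{-m}e^{-|q|^2}$.
\end{proof}

\subsection{The conditional expectation of the curvature}

Let $g$ be a \kahler metric on $Z$. At a point $(z,q)\in\xcal$ with $Q_z(v,\cdot)\ne0$, set
\begin{equation}\label{psi}
\psi_g(z,q)=\sum_{\alpha=1}^{n-1}R(v,\bar v,w_\alpha,\bar w_\alpha),
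\end{equation}
where $\{w_\alpha\}$ is a Fubini--Study orthonormal basis of $\ker Q_z(v,\cdot)$. Put $\psi_g=0$ at the remaining points. Note that $|\psi_g|$ is bounded by a constant times $|q|^2$.

\begin{prop}\label{cond}
For every $z\in Z$,
$$\E\Big[\,|Q_z(v,\cdot)|^2\,\psi_g(z,q)\,\Big|\,P_q(z)=0\Big]=\ical_g(z).$$
\end{prop}

\begin{proof}
In the basis \eqref{takagi}, the kernel of $Q_z(v,\cdot)$ is the orthogonal complement of $\tilde v=\sum\si_i\bar v_ie_i$, and $|\tilde v|=|Q_z(v,\cdot)|$. Hence
$$|Q_z(v,\cdot)|^2\,\psi_g=|\tilde v|^2\sum_jR(v,\bar v,e_j,\bar e_j)-R(v,\bar v,\tilde v,\overline{\tilde v}).$$
The conditioned vector $v$ is standard Gaussian, so \eqref{wick} and \eqref{symm} give
\begin{align*}
\E\Big[|\tilde v|^2\sum_jR(v,\bar v,e_j,\bar e_j)\Big]
&=|\si|^2\sum_{i,j}R_{i\bar ij\bar j}+\sum_{i,j}\si_i^2R_{i\bar ij\bar j},\\
\E\,R(v,\bar v,\tilde v,\overline{\tilde v})
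&=\sum_{i,j}\si_i^2R_{i\bar ij\bar j}+\sum_{i,j}\si_i\si_jR_{i\bar ji\bar j}.
\end{align*}
The difference of these two expressions is \eqref{I}.
\end{proof}

\section{Proof of Theorem \ref{integral}}

By the Euler sequence
$$0\to\ocal(-1)\to V\otimes\ocal\to T\CP^m\otimes\ocal(-1)\to0,$$
a vector $q\in V$ defines a holomorphic section $X_q$ of $T\CP^m\otimes\ocal(-1)$. At a point $z\in\Gamma_q$ we have $X_q(z)=v\otimes z$, with $v\in T_z$ as in \eqref{v}. Thus $X_q$ restricts to a holomorphic section of $TZ\otimes\ocal(-1)$ over $\Gamma_q$.

Give this bundle the product of $g$ and the standard metric of $\ocal(-1)$. Suppose that $P_q$ vanishes transversally. By \eqref{bochner}, each $w\in T^{1,0}_z\Gamma_q$ satisfies
\begin{equation}\label{levi}
(\partial\bar\partial|X_q|_g^2)(w,\bar w)\ge-R(v,\bar v,w,\bar w)+|w|^2\,|v|_g^2 .
\end{equation}
Take the trace of \eqref{levi} with respect to the Fubini--Study metric of $\Gamma_q$. That metric is K\"ahler, so the trace of the left side is a constant multiple of the Laplacian of $|X_q|_g^2$ and has integral zero. We obtain
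\begin{equation}\label{onepolar}
\int_{\Gamma_q}\psi_g(z,q)\,d\vol\ \ge\ (n-1)\int_{\Gamma_q}|v|_g^2\,d\vol\ >\ 0 .
\end{equation}
The last inequality holds because $\Gamma_q$ has positive dimension and $v$ can vanish only at the point $[q]$.

Inequality \eqref{onepolar} holds for almost every $q$. By Lemma \ref{leray} and Proposition \ref{cond},
$$\frac1\pi\int_Z\ical_g\,d\vol=\E\int_{\Gamma_q}\psi_g(z,q)\,d\vol>0,$$
which proves Theorem \ref{integral}.\qed

\section{Proof of Theorem \ref{obstruction}: Random asymptotic vectors}

Theorem \ref{obstruction} follows from Theorem \ref{integral} and the next proposition, applied at each point of $Z$. It is essential that $\theta$ does not depend on $n$.

\begin{prop}\label{algebra}
There is an absolute constant $\theta\in(0,\frac12]$ with the following property. Let $\si_1\ge\dots\ge\si_n\ge0$ satisfy $\si_1^2\le\theta|\si|^2$. Let $R$ be a tensor on $\C^n$ with the symmetries \eqref{symm}, and suppose that $R(u,\bar u,u,\bar u)\le0$ whenever $\sum\si_iu_i^2=0$. Then
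$$\ical:=|\si|^2\sum_{i,j}R_{i\bar ij\bar j}-\sum_{i,j}\si_i\si_jR_{i\bar ji\bar j}\ \le\ 0 .$$
\end{prop}

The case $\si=0$ is trivial, so we normalize $|\si|=1$. Put
$$a_{ij}=R_{i\bar ji\bar j},\qquad b_{ij}=R_{i\bar ij\bar j}\quad(i\ne j),\qquad b_{ii}=0 .$$
The matrix $(b_{ij})$ is real and symmetric. We write $b(x,x')=\sum b_{ij}x_ix'_j$ and $\one=(1,\dots,1)$. Then
\begin{equation}\label{Iab}
\ical=\sum_{i,j}a_{ij}(\de_{ij}-\si_i\si_j)+b(\one,\one).
\end{equation}

Let $y\in\C^n$ satisfy $\sum\si_iy_i=0$, and write $\hat y=(|y_1|,\dots,|y_n|)$. Choose each $u_i$ independently and uniformly from the square roots of $y_i$. Every resulting vector satisfies $\sum\si_iu_i^2=0$. In the average of $R(u,\bar u,u,\bar u)$, only terms whose four indices match in pairs survive. Using \eqref{symm}, we get
\begin{equation}\label{signs}
\sum_{i,j}a_{ij}\,y_i\bar y_j+2\,b(\hat y,\hat y)\le0 .
\end{equation}

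Comparing \eqref{Iab} with \eqref{signs}, we look for a random $y$ with covariance $\de_{ij}-\si_i\si_j$ and with $2\,\E\,b(\hat y,\hat y)\ge b(\one,\one)$. The required covariance is that of a Gaussian vector conditioned on $\sum\si_iy_i=0$. We construct a family of other laws with exactly this covariance, and then select one that also satisfies the second requirement.

\subsection{Laws with the conditional covariance}

Let $\rho\in[\frac12,1]^n$. Let $(p_i,p_i')$, $1\le i\le n$, be independent pairs taking the values
$$(1/\rho_i,\,0),\quad(0,\,1/\rho_i),\quad(0,0)$$
with probabilities $\rho_i^2/2$, $\rho_i^2/2$ and $1-\rho_i^2$ respectively. Thus
\begin{equation}\label{pmoments}
0\le p_i,p_i'\le2,\quad p_ip_i'=0,\quad\E p_i=\E p_i'=\frac{\rho_i}2,\quad\E p_i^2=\E (p_i')^2=\frac12 .
\end{equation}
Let $\zeta_1,\dots,\zeta_n$ be uniform on the unit circle, independent of each other and of the pairs. Define
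\begin{equation}\label{y}
\ell=\sum_k\si_kp_k\zeta_k,\qquad\ell'=\sum_k\si_kp'_k\zeta_k,\qquad
y_i=\sqrt2\,(\ell'p_i-\ell p_i')\,\zeta_i .
\end{equation}

\begin{lem}\label{covariance}
For every $\rho\in[\frac12,1]^n$, the vector $y$ satisfies $\sum\si_iy_i=0$ and $\E(y_i\bar y_j)=\de_{ij}-\si_i\si_j$.
\end{lem}

\begin{proof}
We have $\sum\si_iy_i=\sqrt2(\ell'\ell-\ell\ell')=0$. Next, write
$$y_i=\sum_{k\ne i}\si_kM_{ik}\,\zeta_i\zeta_k,\qquad M_{ik}=\sqrt2\,(p_ip_k'-p_kp_i')=-M_{ki}.$$
By \eqref{pmoments}, $\E M_{ik}^2=1$ for $i\ne k$. The products $\zeta_i\zeta_k$, indexed by unordered pairs, are orthonormal. Hence $\E|y_i|^2=\sum_{k\ne i}\si_k^2=1-\si_i^2$. For $i\ne j$, only the pair $\{i,j\}$ contributes to $\E(y_i\bar y_j)$, and it gives $\si_i\si_j\,\E(M_{ij}M_{ji})=-\si_i\si_j$.
\end{proof}

Taking expectations in \eqref{signs} and using \eqref{Iab}, we obtain
\begin{equation}\label{Psi}
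\ical\le-\Psi(\rho)\quad\mbox{for all }\rho\in[\tfrac12,1]^n,\qquad
\Psi(\rho):=2\,\E\,b(\hat y,\hat y)-b(\one,\one).
\end{equation}

\subsection{The choice of the law}

We choose $\rho$ at random. Let $\ep=(\ep_0,\ep_1,\dots,\ep_n)$ be independent uniform signs, and set
\begin{equation}\label{rho}
\rho_i=\Big(\frac4{4+\pi}\Big)^{1/2}\Big(1+\frac{\ep_0}5\Big)^{1/2}\Big(1+\frac{\ep_i}5\Big).
\end{equation}
Then $0.28<\rho_i^2<0.97$, so $\rho\in[\frac12,1]^n$. From now on, expectations and $L^2$ norms include the average over $\ep$, unless we condition on it. In particular, $\Psi(\rho)$ is a function of $\ep$. Define
$$Y=\frac{4+\pi}4\,b(\rho,\rho)-b(\one,\one),$$
and, with $\beta_i=\sum_jb_{ij}$,
$$K^2=b(\one,\one)^2+\sum_i\beta_i^2+\sum_{i,j}b_{ij}^2,\qquad K\ge0 .$$

\begin{lem}\label{fluct}
We have $\E Y=0$ and $\E|Y|\ge K/675$.
\end{lem}

\begin{proof}
Since $b$ has zero diagonal,
$$Y=\frac{\ep_0}5\,b(\one,\one)+\Big(1+\frac{\ep_0}5\Big)\Big(\frac25\sum_i\beta_i\ep_i+\frac2{25}\sum_{i<j}b_{ij}\ep_i\ep_j\Big).$$
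This polynomial has degree at most $3$ and no constant term. Distinct products of signs are orthonormal, so $\|Y\|_2\ge K/25$. Now apply \eqref{bonami}.
\end{proof}

\begin{lem}\label{approx}
We have $\E|\Psi(\rho)-Y|\le C_0\,\si_1^{1/3}K$.
\end{lem}

\begin{proof}
Since $p_ip_i'=0$, we have $\hat y=\sqrt2\,(|\ell'|\,p+|\ell|\,p')$. For fixed $p,p'$, the sums $\ell$ and $\ell'$ involve disjoint sets of the $\zeta_k$ and are therefore independent. Let $\E_\zeta$ denote the average over the $\zeta_k$ alone, and put
$$S=\sum\si_i^2p_i^2,\qquad S'=\sum\si_i^2(p_i')^2,\qquad G=\E_\zeta|\ell|\cdot\E_\zeta|\ell'| .$$
Then
$$W:=2\,\E_\zeta\,b(\hat y,\hat y)=4S'\,b(p,p)+8G\,b(p,p')+4S\,b(p',p').$$
We compare $W$ with
$$W_0=2\,b(p,p)+\pi\,b(p,p')+2\,b(p',p').$$
Because $b$ has zero diagonal, \eqref{pmoments} gives $\E[W_0\mid\ep]=\frac{4+\pi}4\,b(\rho,\rho)$. Hence
\begin{equation}\label{WW}
\Psi(\rho)-Y=\E[W-W_0\mid\ep].
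\end{equation}

Given $\ep$, each of $S,S'$ has mean $\frac12$ and variance at most $16\sum\si_i^4\le16\si_1^2$. Both lie in $[0,4]$. Also $\sum(\si_ip_i)^3\le8\si_1$, and likewise for $p'$. Lemma \ref{clt} therefore gives $|G-\frac\pi4\sqrt{SS'}|\le C\si_1^{1/3}$. Since $|\sqrt S-\sqrt{1/2}|\le\sqrt2\,|S-\frac12|$, it follows that
\begin{equation}\label{coeffs}
\|S-\tfrac12\|_2+\|S'-\tfrac12\|_2+\|G-\tfrac\pi8\|_2\le C\si_1^{1/3}.
\end{equation}

Next we condition on $\ep_0$ only. The pairs $(p_i,p_i')$ are then independent and identically distributed, and both entries have the same mean $t\in[0,\frac12]$. Write $p_i=t+x_i$ and $p_i'=t+x_i'$, where $x_i,x_i'$ are centered and bounded by $2$. Then
$$b(p,p')=t^2\,b(\one,\one)+t\sum_i\beta_i(x_i+x_i')+\sum_{i<j}b_{ij}(x_ix_j'+x_jx_i').$$
The summands are mutually orthogonal, so $\|b(p,p')\|_2\le CK$. The same argument applies to $b(p,p)$ and $b(p',p')$. By \eqref{coeffs} and the Cauchy--Schwarz inequality, $\E|W-W_0|\le C_0\si_1^{1/3}K$. The lemma now follows from \eqref{WW}.
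\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
Choose $\theta\in(0,\frac12]$ so that $2C_0\theta^{1/6}<1/675$. Suppose that $\ical>0$. By \eqref{Psi}, $\Psi(\rho)<0$ for every $\ep$. In particular $b\ne0$, so $K>0$. Since $\E Y=0$,
$$\E|\Psi(\rho)|=-\E\Psi(\rho)=\E\big(Y-\Psi(\rho)\big)\le\E|\Psi(\rho)-Y| .$$
Lemmas \ref{fluct} and \ref{approx} now give
$$\frac K{675}\le\E|Y|\le2\,\E|\Psi(\rho)-Y|\le2C_0\theta^{1/6}K,$$
a contradiction. This proves the proposition, and with it Theorem \ref{obstruction}.
\end{proof}

\section{Proof of Theorem \ref{random}}

We verify \eqref{balanced} by controlling the normalized Hessian
$$A_s(z)=\frac{D^2s_z|_{z^\perp}}{\sqrt{N(N-1)}}$$
at all points of $\CP^m$. Throughout this section, $m$ exceeds a sufficiently large absolute constant. In particular, this lower bound does not depend on $N$.

\subsection{Reduction to a finite set}

We use the scaled distance $d(z,w)=\sqrt N\dist(z,w)$. Let $\ncal\subset\CP^m$ be a maximal set whose points are at mutual scaled distances at least $\de=m^{-2}$. Every point of $\CP^m$ is then within $\de$ of $\ncal$.

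A ball of scaled radius $r$ has measure at most $(r/\sqrt N)^{2m}$, and a ball of scaled radius $\de/2$ has measure at least $(\de/(\pi\sqrt N))^{2m}$. Comparing volumes, we find that for $r\ge\de$,
\begin{equation}\label{count}
\#\{y\in\ncal:d(x,y)\le r\}\le(5m^2r)^{2m},\qquad\#\ncal\le(8m^2\sqrt N)^{2m}.
\end{equation}

\begin{lem}\label{net}
There is an absolute constant $\eta\in(0,\frac13)$ with the following property. If $Z_s$ is smooth and
\begin{equation}\label{netcond}
|s(x)|<3\eta m,\qquad|A_s(x)|>m/3\qquad\mbox{for all }x\in\ncal,
\end{equation}
then $Z_s$ satisfies \eqref{balanced}.
\end{lem}

\begin{proof}
Let $M$ be the maximum of $|s|$ on the unit sphere. For a unit vector $w\perp z$ and $|t|=N^{-1/2}$, we have $|s(z+tw)|\le M(1+|t|^2)^{N/2}\le\sqrt e\,M$. Cauchy's estimate and polarization give
\begin{equation}\label{cauchy}
|D^ks_z(w_1,\dots,w_k)|\le C_1MN^{k/2},\qquad k=1,2,3,
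\end{equation}
for unit vectors $w_j\perp z$, with $C_1=27\sqrt e$. In particular, $\|A_s(z)\|\le2C_1M$.

Any two points of $\CP^m$ are joined by a minimizing geodesic of the form $z_t=(\cos t)z+(\sin t)w$, with $w\perp z$ a unit vector. An orthonormal basis of $z_t^\perp$ is given by $w_1=\dot z_t$ and constant vectors $w_2,\dots,w_m$. Since $\dot w_1=-z_t$, formulas \eqref{euler} and \eqref{cauchy} give
$$\Big|\frac d{dt}s(z_t)\Big|\le C_1M\sqrt N,\qquad
\Big|\frac d{dt}D^2s_{z_t}(w_i,w_j)\Big|\le3C_1MN^{3/2}.$$
Thus, for the scaled distance, $|s|$ has Lipschitz constant at most $C_1M$, and $|A_s|$ has Lipschitz constant at most $6C_1Mm$.

Define $\eta$ by $(8C_1\eta)^2=\theta/32$. By \eqref{netcond}, $M\le3\eta m+C_1M\de$, so $M\le4\eta m$. Therefore, at every point $z$,
$$\|A_s(z)\|^2\le\frac{\theta m^2}{32},\qquad|A_s(z)|\ge\frac m3-24C_1\eta\ge\frac m4 .$$
Let $z\in Z_s$, and let $A'$ be the restriction of $A_s(z)$ to $T_z$. In a suitable orthonormal basis, $A'$ is obtained by deleting one row and one column, each of length at most $\|A_s(z)\|$. Since $\theta\le\frac12$,
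$$|A'|^2\ge\frac{m^2}{16}-\frac{\theta m^2}{16}\ge\frac{m^2}{32},\qquad
\|A'\|^2\le\frac{\theta m^2}{32}\le\theta|A'|^2 .$$
By \eqref{Q}, $Q_z$ is a multiple of $A'$. Hence \eqref{balanced} holds.
\end{proof}

We define $\ucal_N$ to be the set of sections that satisfy \eqref{netcond} and have a smooth zero divisor. This set is open. By Lemma \ref{net} and Theorem \ref{obstruction}, no $Z_s$ with $s\in\ucal_N$ carries a \kahler metric with $H_g\le0$. Almost every section has a smooth zero divisor, so it remains to estimate the probability of \eqref{netcond}.

\subsection{Proof for $N\le e^{cm}$}

By unitary invariance, the law of $s(x)$ and $A_s(x)$ can be computed at $x=(1,0,\dots,0)$. There \eqref{ensemble} shows that $s(x)$ is a standard complex Gaussian, and that $|A_s(x)|^2$ is twice a sum of $m(m+1)/2$ independent variables $|\xi_\alpha|^2$. Since $\E e^{-|\xi_\alpha|^2}=\frac12$, Markov's inequality gives
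$$\Prob\big(|A_s(x)|<m/2\big)\le e^{m^2/8}\,2^{-m^2/2}\le e^{-m^2/5}.$$
Also $\Prob(|s(x)|>\eta m)=e^{-\eta^2m^2}$. Hence, for every $x$ and every $N\ge2$,
\begin{equation}\label{onepoint}
\Prob\big(|s(x)|>\eta m\ \mbox{ or }\ |A_s(x)|<m/2\big)\le2e^{-\eta^2m^2}.
\end{equation}
Put $c=\eta^2/4$. If $N\le e^{cm}$, then \eqref{count} and \eqref{onepoint} yield
$$\Prob(s\notin\ucal_N)\le2\,(8m^2)^{2m}N^me^{-4cm^2}\le e^{-cm^2}.$$
This proves the theorem in this range of degrees.

\subsection{The case of arbitrary degree}

Since $e^{cm}\ge m$ for large $m$, it now suffices to show that \eqref{netcond} has positive probability whenever $N\ge m$. We split $s$ into independent localized pieces.

Partition $\CP^m$ into Borel sets $U_y$, $y\in\ncal$, with $U_y$ contained in the ball of scaled radius $\de$ about $y$. Let $s_y$ be independent centered complex Gaussian sections with covariance operators
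$$d_N\int_{U_y}\Phi_w\otimes\Phi_w^*\,d\mu(w).$$
By \eqref{resolution}, the sum $s=\sum_ys_y$ has the law \eqref{ensemble}. Fix a unit representative for each $x\in\ncal$, and consider the linear map $J_xs=(s(x),A_s(x))$, with $|J_xs|^2=|s(x)|^2+|A_s(x)|^2$. We call $x,y\in\ncal$ {\it distant} if $d(x,y)\ge m^2$, and we then write $\tau_{xy}=e^{-d(x,y)^2/8}$.

\begin{lem}\label{decay}
If $x,y\in\ncal$ are distant, then $\E|J_xs_y|^2\le\tau_{xy}^4$. Moreover, for each $x\in\ncal$,
$$\sum_{y\ \mathrm{distant\ from}\ x}\tau_{xy}\le e^{-m^3}.$$
\end{lem}

\begin{proof}
By the definition of $s_y$,
$$\E|J_xs_y|^2=d_N\int_{U_y}|J_x\Phi_w|^2\,d\mu(w).$$
Since $N\ge m$, we have $d_N\,\mu(U_y)\le(2N)^m(\de^2/N)^m\le1$. Let $t=\dist(x,w)$ and $r=\sqrt N\,t$. Differentiating $\langle z,w\rangle^N$ and using $\cos t\le e^{-t^2/2}$ and $N\ge8$, we find
$$|J_x\Phi_w|^2=\cos^{2N}t+N(N-1)\cos^{2N-4}t\,\sin^4t\le(1+r^4)\,e^{-3r^2/4}.$$
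For $w\in U_y$ we have $|r-d(x,y)|\le1$. As $d(x,y)\ge m^2$ is large, the right side is at most $e^{-d(x,y)^2/2}=\tau_{xy}^4$.

For the second assertion, \eqref{count} bounds the sum by
$$\sum_{j\ge m^2}\big(5m^2(j+1)\big)^{2m}e^{-j^2/8}\le\sum_{j\ge m^2}(10j^2)^{2\sqrt j}e^{-j^2/8}\le e^{-m^3}.\qedhere$$
\end{proof}

For $x\in\ncal$, let $s^x$ be the sum of the $s_y$ with $d(x,y)<m^2$. Let $B_x$ be the event that at least one of the following holds:
\begin{enumerate}
\item[i)] $|s^x(x)|>2\eta m$ or $|A_{s^x}(x)|<2m/5$;
\item[ii)] $|J_{x'}s_x|>\tau_{x'x}$ for some $x'\in\ncal$ distant from $x$.
\end{enumerate}

If (i) holds, then either $|J_x(s-s^x)|>1$ or the event in \eqref{onepoint} occurs. By independence and Lemma \ref{decay}, $\E|J_x(s-s^x)|^2\le\sum_y\tau_{xy}^4\le e^{-m^3}$. By Chebyshev's inequality and the same lemma, (ii) has probability at most $\sum_{x'}\tau_{x'x}^2\le e^{-m^3}$. Consequently,
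$$\Prob(B_x)\le2e^{-\eta^2m^2}+2e^{-m^3}\le4e^{-\eta^2m^2}.$$

The event $B_x$ is determined by the $s_y$ with $d(x,y)<m^2$. It is therefore independent of the family of all $B_{x'}$ with $d(x,x')\ge2m^2$. By \eqref{count}, at most $(10m^4)^{2m}$ indices lie outside this family, including $x$ itself. For large $m$,
$$e\cdot4e^{-\eta^2m^2}\,(10m^4)^{2m}\le1,$$
and this condition does not involve $N$. By the local lemma, with positive probability no $B_x$ occurs.

On that event, the failure of (ii) at every point of $\ncal$ gives $|J_x(s-s^x)|\le\sum_y\tau_{xy}\le1$ for all $x\in\ncal$. The failure of (i) then gives
$$|s(x)|\le2\eta m+1<3\eta m,\qquad|A_s(x)|\ge\frac{2m}5-1>\frac m3 .$$
Thus \eqref{netcond} has positive probability, and $\ucal_N$ is nonempty. This completes the proof of Theorem \ref{random}.\qed

\section{Comparison of bisectional and holomorphic sectional curvature}

We end by explaining why the two curvature conditions need different arguments, and where the present argument stops.

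\subsection{One polar and the average over all polars}

Inequality \eqref{onepolar}, for a single generic $q$, already excludes nonpositive bisectional curvature on every hypersurface in Theorem \ref{integral}. It involves pairs $(v,w)$ with $Q_z(v,w)=0$, and $v$ is tangent to $\Gamma_q$ only where $v$ is asymptotic. To reach holomorphic sectional curvature, we need all the polars through $z$ together with the symmetries \eqref{symm}.

The weight $|Q_z(v,\cdot)|^2$ in Lemma \ref{leray} reflects the distinction drawn in \cite{SZZ} between conditioning a section to vanish at a point and conditioning its zero set to pass near that point. Under the first conditioning, $v$ is isotropic. Under the second, its law is reweighted by $|Q_z(v,\cdot)|^2$. This weight cancels the denominator in the projection onto $\ker Q_z(v,\cdot)$, which is why Proposition \ref{cond} is an exact polynomial identity.

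\subsection{The condition on the principal curvatures}\label{limits}

Proposition \ref{algebra} is false for every $\theta>\frac12$. Indeed, for $\lambda\in\R^n$, the tensor
$$R_{i\bar jk\bar l}=-\tfrac12\lambda_i\lambda_k\,(\de_{ij}\de_{kl}+\de_{il}\de_{kj})$$
has the symmetries \eqref{symm}, and $R(u,\bar u,u,\bar u)=-(\sum\lambda_i|u_i|^2)^2\le0$. Take $\lambda_1=1$ and $\lambda_i=-1/(n-1)$ for $i\ge2$. If $|\si|=1$, then
$$\ical=\sum_i\si_i^2\lambda_i^2-\frac12\sum_i\lambda_i^2\ \ge\ \si_1^2-\frac n{2(n-1)},$$
which is positive when $\si_1^2>\frac12$ is fixed and $n$ is large.

So the pointwise argument cannot cover all hypersurfaces, and three questions are left open. Does any smooth hypersurface of dimension at least two carry a \kahler metric of negative holomorphic sectional curvature? For fixed $m\ge3$, does the probability that $Z_s$ carries one tend to zero as $N\to\infty$? Can the hypersurfaces of Corollary \ref{hyperbolic} carry Hermitian metrics of negative holomorphic sectional curvature?

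\end{document}
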